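\documentclass[11pt]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{claim}[thm]{Claim}

\DeclareMathOperator{\scal}{Scal}
\DeclareMathOperator{\ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rot}{rot}
\newcommand{\R}{\mathrm{R}}
\newcommand{\Rc}{\mathring{\mathrm{R}}}
\newcommand{\Id}{\mathrm{I}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\ps}[2]{\left\langle #1,#2 \right\rangle}
\newcommand{\eps}{\varepsilon}

\title{Ricci flow invariant cones and sphere theorems with arbitrarily weak pinching.}
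\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
We construct Ricci flow invariant cones of positive sectional curvature whose pinching is arbitrarily weak. They show that, for every $\delta>0$, a closed pointwise $\delta$-pinched manifold flows to a spherical space form if the mean singular value of each curvature endomorphism $\R(x,y)$ is at most $\eps(\delta)K_{\min}$. The constant $\eps(\delta)$ does not depend on the dimension, and $\mathbb{CP}^{n/2}$ shows that this order is optimal. As a corollary, we obtain a differentiable sphere theorem under $K_{\min}\geq 2n^{-\gamma}\|\R\|>0$, where $\|\R\|$ is the norm of the curvature operator and $\gamma>0$ is an absolute constant.

We also prove a topological version, in which no pinching is assumed and $\eps(\delta)$ is replaced by $1/2000$.
\end{abstract}

Brendle and Schoen \cite{BS} proved that the Ricci flow deforms a strictly $1/4$-pinched metric to a round one. Petersen and Tao \cite{PT} classified simply connected manifolds with pinching $1/4-\eps(n)$. Abresch and Meyer \cite{AM} obtained a topological sphere theorem in odd dimensions with a fixed constant very slightly below $1/4$. Further down there are other manifolds: positively curved metrics have recently been found on $\mathbb{S}^2\times\mathbb{S}^2$ \cite{BH} and on $\mathbb{S}^m\times\mathbb{S}^m$ for $m\leq7$ \cite{LP}.

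Richard and Seshadri \cite{RS} explained why the method of invariant cones stops at $1/4$. They showed that a Ricci flow invariant curvature cone which has $\mathbb{CP}^{n/2}$, or any other Einstein symmetric space of positive scalar curvature and nonconstant sectional curvature, in its interior contains all operators of nonnegative scalar curvature. So in even dimensions no useful invariant cone contains all $\delta$-pinched operators when $\delta<1/4$.

It is natural to ask how much of positive sectional curvature this obstruction really removes. We show that in high dimensions one feature of $\mathbb{CP}^{n/2}$ is responsible for it: parallel transport around a small loop can rotate a definite proportion of the tangent space at a definite rate.

Let $\R$ be an algebraic curvature operator on $\mathbb{R}^n$, with extremal sectional curvatures $K_{\min}$ and $K_{\max}$. It is \emph{$\delta$-pinched} if $K_{\min}\geq\delta K_{\max}>0$. Let $\Omega(x,y)$ be the skew-symmetric matrix $\R(x,y,\cdot,\cdot)$, and let $\|\cdot\|_1$ denote the sum of the singular values. We define the \emph{mean rotation} of $\R$ by
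\[\rot(\R)=\frac1n\max_{|x|=|y|=1}\|\Omega(x,y)\|_1 .\]
For nonnegative sectional curvature one always has $\frac2nK_{\max}\leq\rot(\R)\leq\frac43K_{\max}$. The unit sphere and the product of two unit spheres have $\rot=2/n$. The Fubini--Study metric with $K_{\min}=1$ has $\rot=2+4/n$.

\begin{thm}\label{thm:main}
There is an absolute constant $\alpha$ with the following property. Let $\delta\in(0,1]$, $\eps(\delta)=(\delta/2)^\alpha$ and $n\geq2/\eps(\delta)$. Then there is a Ricci flow invariant curvature cone $\cC\subset S^2_B\Lambda^2\mathbb{R}^n$ such that:
\begin{enumerate}[(i)]
\item $\cC$ contains every $\delta$-pinched $\R$ with $\rot(\R)\leq\eps(\delta)K_{\min}$.
\item Every nonzero element of $\cC$ is $(\delta^4/2048)$-pinched.
\item If the curvature of a closed manifold lies in $\cC\setminus\{0\}$ at every point, then the normalized Ricci flow converges to a metric of constant positive curvature.
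\end{enumerate}
In particular, a closed manifold which satisfies the hypothesis of (i) at every point is diffeomorphic to a spherical space form.
\end{thm}

\begin{rem}
When $\delta<1/4$ and $n\geq4$ is even, the bound in (i) cannot be relaxed to $\rot(\R)\leq4K_{\min}$. Indeed $\mathbb{CP}^{n/2}$ would be in the interior of $\cC$, contrary to \cite{RS}. So the dependence on $n$ is optimal.

The theorem can also be read as a structure result. A closed $\delta$-pinched manifold which is not diffeomorphic to a space form has a tangent plane for which $\Omega(x,y)$ has at least $\frac38\delta\eps(\delta)n$ singular values larger than $\frac12\delta\eps(\delta)K_{\max}$. This follows from (i) and the bound $\|\Omega(x,y)\|\leq\frac43K_{\max}$.
\end{rem}

Our second result removes the pinching assumption, at the cost of a topological conclusion.

\begin{thm}\label{thm:top}
Let $M^n$ be a closed simply connected manifold of positive sectional curvature. If $\rot(\R)\leq K_{\min}/2000$ at every point, then $M$ is homeomorphic to $\mathbb{S}^n$.
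\end{thm}

By the example of $\mathbb{CP}^{n/2}$, this is sharp up to the numerical constant. Both theorems have consequences for the norm $\|\R\|$ of the curvature operator on $\Lambda^2\mathbb{R}^n$. These are sphere theorems whose pinching constants tend to zero.

\begin{cor}\label{cor:op}
There is an absolute constant $\gamma>0$ such that the following holds for every closed manifold $M^n$ of positive sectional curvature.
\begin{enumerate}[(i)]
\item If $K_{\min}\geq2n^{-\gamma}\|\R\|$ at every point, then $M$ is diffeomorphic to a spherical space form.
\item If $K_{\min}\geq3000\,n^{-1/2}\|\R\|$ at every point, then the universal cover of $M$ is homeomorphic to $\mathbb{S}^n$.
\end{enumerate}
\end{cor}

For instance, every positively curved metric on a product of two closed manifolds, of total dimension $n$, has a point where $K_{\min}<3000\,n^{-1/2}\|\R\|$.

\begin{rem}
The sphere theorems of Micallef--Moore \cite{MM}, B\"ohm--Wilking \cite{BW} and Brendle \cite{Br}, and the classification by Brendle and Tsiamis \cite{BT}, concern manifolds of positive isotropic curvature. Our hypotheses do not imply this condition. Extend the Fubini--Study operator of $\mathbb{CP}^2$ and the identity $\Id_4$ of $\Lambda^2\mathbb{R}^4$ by zero. Then $\Id+s(\R_{\mathbb{CP}^2}-\Id_4)$ has sectional curvatures in $[1,1+3s]$ and mean rotation at most $(2+10s)/n$, and it has a negative isotropic curvature when $s>1$.

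Our hypotheses also allow $K_{\min}$ to be an arbitrarily small fraction of the average sectional curvature. This is excluded in Huisken's theorem \cite{Hu}, and in the work on Yau's pinching problem (see \cite{Ge} and its references), where the fraction tends to $1$.

On the other hand, our results only have content in large dimensions, and we have not tried to optimize the constants. They do not contain the $1/4$-pinching theorem. We do not know whether the hypothesis of Theorem \ref{thm:top} determines the smooth structure.
\end{rem}

The idea behind Theorem \ref{thm:main} is as follows. Let $\Rc$ be the action of $\R$ on symmetric matrices. When $\rot(\R)$ is small, Hamilton's ODE is close to $\frac{d}{dt}\Rc=\Rc^2$. Positive sectional curvature makes $\Rc$ a positive map. As in Doeblin's proof of mixing for Markov chains, one can then split off a rank one piece at a definite rate, and these pieces add up to a positive curvature operator. We record the splitting in auxiliary variables, and obtain $\cC$ as the projection of an invariant cone in the larger space. The delicate point is that the anisotropy of the Ricci tensor does not decay to leading order. It has to be followed to the next order in $1/n$.

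Section \ref{sec:alg} rewrites Hamilton's ODE in terms of $\Rc$. The cone is defined in Section \ref{sec:def} and shown to be invariant in Section \ref{sec:inv}. Section \ref{sec:conv} completes the proof of Theorem \ref{thm:main}. Theorem \ref{thm:top} is proved in Section \ref{sec:top} by an independent argument with harmonic two-spheres, and Corollary \ref{cor:op} is deduced there. Three general lemmas are collected in an appendix.

\section{Curvature operators, symmetric matrices and Hamilton's ODE}\label{sec:alg}

We use the terminology of \cite{RS}. A \emph{curvature cone} is a closed convex $O(n)$-invariant cone in $S^2_B\Lambda^2\mathbb{R}^n$ with the identity $\Id$ in its interior. It is \emph{Ricci flow invariant} if it is preserved by Hamilton's ODE $\R'=Q(\R)$, where
\[Q(\R)_{ijkl}=\sum_{p,q}\Bigl(\tfrac12\R_{ijpq}\R_{klpq}+\R_{ipkq}\R_{jplq}-\R_{iplq}\R_{jpkq}\Bigr)\]
and $\R_{1212}$ is a sectional curvature. By Hamilton's maximum principle \cite{Ha}, every closed convex $O(n)$-invariant set preserved by this ODE is preserved by the Ricci flow on closed manifolds.

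For matrices and linear maps, $|\cdot|$ is the Hilbert--Schmidt norm and $\|\cdot\|$ the operator norm. Let $\cS$ be the space of symmetric $n\times n$ matrices, with $\ps{A}{B}=\tr AB$. We write $x\odot y=\frac12(xy^T+yx^T)$ and $x\wedge y=xy^T-yx^T$. An endomorphism of $\cS$ is \emph{positive} if it preserves the cone of nonnegative matrices. For $L\in\mathrm{End}(\cS)$ and $x\in\mathbb{R}^n$, define
\[L_x:\mathbb{R}^n\to\cS,\qquad L_xv=L(x\odot v).\]
Note that $|L|^2=\sum_p|L_{e_p}|^2$.

For $A,B\in\cS$, let $A\otimes B$ be the endomorphism $H\mapsto\ps{B}{H}A$. Let $A\wedge B$ be half the Kulkarni--Nomizu product, so that $\id\wedge\id=\Id$. If $A,B\geq0$, then $A\wedge B$ is a nonnegative curvature operator. Let $\Gamma$ be the linear map from $\mathrm{End}(\cS)$ to curvature operators with $\Gamma(A\otimes B)=A\wedge B$. Explicitly, put $L_{xy}(v,w)=\ps{L(y\odot w)}{x\odot v}$. Then
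\begin{equation}\label{eq:Gamma}
\Gamma(L)(x,y,v,w)=\tfrac12\bigl(L_{xy}(v,w)-L_{xy}(w,v)+L_{yx}(w,v)-L_{yx}(v,w)\bigr).
\end{equation}

To a curvature operator $\R$ we associate the self-adjoint map $\Rc\in\mathrm{End}(\cS)$ given by
\[\Rc(H)(x,y)=\sum_{p,q}\R(x,e_p,y,e_q)H_{pq}.\]
Thus $\Rc(\id)=\ric$ and $\tr\Rc(H)=\ps{\ric}{H}$. Put $S(x,y)=\Rc(x\odot y)$, so that $J_x=S(x,x)$ is the Jacobi operator. The map $\Rc$ is positive exactly when $K_{\min}\geq0$. By the Bianchi identity,
\begin{equation}\label{eq:split}
\R(x,v,y,w)=S(x,y)(v,w)+\tfrac12\Omega(x,y)(v,w).
\end{equation}
We write $\Omega_x$ for the map $v\mapsto\Omega(x,v)$, and use the norm
\[N(\R)=\max_{|x|=|y|=1}|\Omega(x,y)|.\]

\begin{lem}\label{lem:Q}
We have $Q(\R)=\Gamma(\Rc^2)+Q_1(\R)$, where
\[Q_1(\R)(x,y,v,w)=\tfrac12\ps{\Omega(x,y)}{\Omega(v,w)}+\tfrac14\ps{\Omega(x,v)}{\Omega(y,w)}-\tfrac14\ps{\Omega(x,w)}{\Omega(y,v)}.\]
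In particular,
\begin{equation}\label{eq:Qsec}
Q(\R)(x,u,x,u)=\ps{J_x}{J_u}-|S(x,u)|^2+\tfrac34|\Omega(x,u)|^2 .
\end{equation}
Along Hamilton's ODE we have $\ric'=\Rc(\ric)$, $\scal'=|\ric|^2$ and $\Rc'=\Rc^2+\Theta$, where
\begin{equation}\label{eq:Theta}
\Theta(H)(x,y)=\sum_{p,q}H_{pq}\Bigl(\tfrac34\ps{\Omega(x,e_p)}{\Omega(y,e_q)}-\ps{S(x,e_p)}{S(y,e_q)}\Bigr).
\end{equation}
\end{lem}
\begin{proof}
Insert \eqref{eq:split} in the last two terms of $Q$. Symmetric and skew matrices are orthogonal, and
\[\Gamma(\Rc^2)(x,y,v,w)=\ps{S(x,v)}{S(y,w)}-\ps{S(x,w)}{S(y,v)}.\]
This gives the first formula and \eqref{eq:Qsec}. Contracting with $H$ gives \eqref{eq:Theta}. The equations for $\ric$ and $\scal$ are the classical ones.
\end{proof}

\begin{lem}\label{lem:bounds}
Suppose that the sectional curvatures of $\R$ lie in $[0,K]$, and let $N=N(\R)$. For unit vectors $x,y$,
\begin{gather*}
\|\Omega(x,y)\|\leq\tfrac43K,\qquad\|\Rc_x\|\leq\sqrt nK,\qquad|\Rc_x|\leq|\Omega_x|\leq\sqrt nN,\\
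N(Q_1(\R))\leq\sqrt nN^2,\qquad\|\Theta_x\|\leq2nKN .
\end{gather*}
\end{lem}
\begin{proof}
Since $4S(x,y)=J_{x+y}-J_{x-y}$, we have $\|S(x,y)\|\leq K$. This gives the second bound. It also gives the first, because
\[\tfrac32\R(x,y,v,w)=S(x,v)(y,w)-S(x,w)(y,v).\]
The third follows from \eqref{eq:split}.

For the fourth, write $\Omega(x,y)=\sum\lambda_jv_j\wedge w_j$ with orthonormal $v_j,w_j$. Then $2\sum|\lambda_j|\leq\sqrt nN$, and the first term of $Q_1(\R)(x,y,\cdot,\cdot)$ is $\sum\lambda_j\Omega(v_j,w_j)$. Each of the other two terms has norm at most $\frac14|\Omega_x|\,\|\Omega_y\|\leq\frac14\sqrt nN^2$.

Finally, $\Theta(x\odot y)$ is the symmetric part of $\frac34\Omega_x^*\Omega_y-\Rc_x^*\Rc_y$. Its norm is at most $\frac34\sqrt nN^2+nKN$, and $N\leq\frac43\sqrt nK$.
\end{proof}

\section{Definition and elementary properties of the cone}\label{sec:def}

Fix $\delta\in(0,1]$. In Sections \ref{sec:def} to \ref{sec:conv}, the letters $c$ and $C$ denote positive constants which depend only on $\delta$, with $c^{-1}$ and $C$ bounded by a fixed power of $2/\delta$. The constants implied by $O(\cdot)$ are of the same kind. Two such constants $C_1,C_2\geq4$ will be fixed in Claim \ref{claim:norms}.

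We use one small parameter $\eta$. It has to satisfy finitely many inequalities of the form $\eta\leq c$, so we can take $\eta=(\delta/2)^{\alpha/11}$ with $\alpha$ a large absolute constant. Thus $\eps(\delta)=\eta^{11}$, and the assumption on $n$ implies
\begin{equation}\label{eq:n}
n\geq\eta^{-10}.
\end{equation}
Put
\[a=\frac4{\delta n},\qquad b=\frac\delta{4n},\qquad a_j=(1+j\eta)a,\qquad b_j=(1-j\eta)b\qquad(j=1,2),\]
and let
\[\cP=\{H\in\cS\ |\ b_2(\tr H)\,\id\leq H\leq a_2(\tr H)\,\id\}.\]
All eigenvalues of $H\in\cP$ lie between $c\tr H/n$ and $C\tr H/n$. Let $\cG$ be the convex cone generated by the maps $A\otimes B$ with $A,B\in\cP$. It is closed, since its generators form a cone over a compact set on which $\tr G(\id)=1$.

A \emph{state} is a quadruple $(\R,G,E,Z)$, where $\R$ is a curvature operator, $G,E\in\mathrm{End}(\cS)$ and $Z\in\cS$. The following quantities depend linearly on the state:
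\begin{gather*}
k=\frac{\scal}{n^2},\qquad\zeta=\frac{\tr Z}{n^2},\qquad Y=\eta^5\sqrt n\,Z+\eta\ric,\qquad\sigma=\frac{\tr Y}{n^2}=\eta^5\sqrt n\,\zeta+\eta k,\\
D=\Rc-G-E,\qquad\Phi=\Rc-\eta^2k\,\id\otimes\id .
\end{gather*}
One should think of $G$ as the part of $\Rc$ that has already been split off, of $E$ as the part that remains, and of $D$ as an error. The matrix $Z$ measures the size of $E$.

For $t\in\{a,b\}$, $H\in\cS$ and a unit vector $u$, put
\[F_t(H,u)=\pm\Bigl(\Rc(H)(u,u)-t\ps{\ric}{H}+t^2\scal H(u,u)\Bigr)+\frac\eta n\ps{Z}{H}.\]
Here and below, the upper sign goes with $t=a$ and the lower sign with $t=b$.

\begin{dfn}
Let $\cK$ be the set of states which satisfy the following conditions.
\begin{enumerate}[(K1)]
\item $b_1\ric(x,x)\leq\R(x,u,x,u)\leq a_1\ric(x,x)$ for orthonormal $x,u$.
\item $F_a(H,u)\leq0$ and $F_b(H,u)\leq0$ for $H\in\cP$ and $|u|=1$.
\item $Z\in\cP$, $Z\leq\ric$, $G\in\cG$ and $G(\id)\leq\ric$.
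\item For $H\in\cP$ and $|y|=1$, the matrices $X_l=E(y\odot e_l)$ satisfy
\[\Bigl\langle H,\ \sum_lX_lY^{-1}X_l-n^{-2}Y\Bigr\rangle\leq0.\]
\item $N(\R-\Gamma(G))\leq C_1\sigma$.
\item $\|D_y\|\leq C_2(k+\sigma)$ for $|y|=1$.
\end{enumerate}
Let $\cC$ be the image of $\cK$ under the projection $(\R,G,E,Z)\mapsto\R$.
\end{dfn}

The function $(X,Y)\mapsto\ps{H}{XY^{-1}X}$ is convex on $\{Y>0\}$, by Schur complements. We understand (K4) as the closure of the set it defines in $\{Y>0\}$. Each condition then defines a closed convex $O(n)$-invariant cone. Condition (K1) is a pinching of the flag curvature, in the sense studied in \cite{AN,NW}.

Taking $H=\id$ in (K2) gives
\begin{equation}\label{eq:ric}
(b-b^2)\scal\cdot\id\leq\ric\leq(a-a^2)\scal\cdot\id .
\end{equation}
Hence $k\geq0$ on $\cK$. By (K1), (K3) and (K6), the whole state is bounded by a multiple of $k$. So $\cK$ has the compact base $\{k=1\}$, the projection is proper on $\cK$, and $\cC$ is closed. Also $Y>0$ on $\cK\setminus\{0\}$. By (K1) and \eqref{eq:ric},
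\begin{equation}\label{eq:sec}
\tfrac14b^2\scal\leq K_{\min}\leq K_{\max}\leq2a^2\scal .
\end{equation}
This proves part (ii) of Theorem \ref{thm:main}.

\begin{lem}\label{lem:basic}
Consider a state in $\cK$ with $k=1$, and let $N=N(\R)$. Then:
\begin{enumerate}[(i)]
\item $\Rc(\cP)\subset\cP$ and $\Phi(\cP)\subset\cP$. The maps $\Rc$ and $1+s\Phi$, for small $s\geq0$, are positive.
\item $\eta\leq\sigma\leq2\eta^5\sqrt n$ and $\sqrt n(1+\sigma)^2\leq6\eta^4n\sigma$.
\item $cn\sigma\,\id\leq Y\leq Cn\sigma\,\id$, and $|E_y|\leq C\sqrt n\,\sigma$ for $|y|=1$.
\item $\|\Phi_x\|\leq C\sqrt n$ and $|\Phi_x|\leq C\sqrt nN$ for $|x|=1$. Moreover $|\Phi|\leq CnN$.
\item $G=\sum A_i\otimes B_i$ with $A_i,B_i\in\cP$ and $\sum\tr A_i\tr B_i\leq n^2$. Moreover $1\leq N\leq C+C_1\sigma$.
\end{enumerate}
The constants $c,C$ here do not depend on $C_1,C_2$.
\end{lem}
\begin{proof}
(i) Let $H\in\cP$. By \eqref{eq:ric}, $\tr\Rc(H)\geq\frac12b\scal\tr H$. So (K2) gives
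\[(1-2a_2)\,b\tr\Rc(H)\leq\Rc(H)(u,u)\leq a\tr\Rc(H).\]
As $2a_2\leq\eta$, the matrix $\Rc(H)$ satisfies the inequalities defining $\cP$ with a margin $c\eta\tr\Rc(H)/n$. Subtracting $\eta^2(\tr H)\,\id$ changes both sides by $O(\eta^2\tr\Rc(H)/n)$, so $\Phi(H)\in\cP$ as well.

The map $\Phi+\eta^2\cdot1$ is the one associated with $\R-\eta^2\Id$, which has positive sectional curvature by \eqref{eq:sec}. Hence $1+s\Phi=(1-s\eta^2)1+s(\Phi+\eta^2\cdot1)$ is positive for small $s\geq0$.

(ii) Use $0\leq\zeta\leq1$ and \eqref{eq:n}.

(iii) By (i), $\ric\in\cP$, so $Y\in\cP$. Now take $H=\id$ in (K4).

(iv) This follows from Lemma \ref{lem:bounds}, \eqref{eq:sec} and $N\geq K_{\max}\geq1$.

(v) We have $\sum\tr A_i\tr B_i=\tr G(\id)\leq n^2$. So $N(\Gamma(G))\leq C\sum\|A_i\|\|B_i\|\leq C$, and we apply (K5).
\end{proof}

\begin{lem}\label{lem:initial}
If $\R$ is $\delta$-pinched and $\rot(\R)\leq\eta^{11}K_{\min}$, then $(\R,0,\Rc,\ric)\in\cK$. Moreover, the cones defined by (K1)--(K6) have a common interior point with $\R=\Id$.
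\end{lem}
\begin{proof}
Normalize $k=1$. The pinching gives (K1), with strict inequalities, and $\ric\in\cP$. For $H\in\cP$ with $\tr H=n$ it gives
\[\frac\delta{2n}\ps{\ric}{H}\leq\Rc(H)(u,u)\leq\frac2{\delta n}\ps{\ric}{H}.\]
We have $\ps{\ric}{H}\geq cn^2$ and $t^2\scal H(u,u)=O(1)$. So (K2) holds strictly whenever $0\leq Z\leq\ric$. Conditions (K3) and (K6) are clear.

Next, $N^2\leq\frac43K_{\max}\,n\rot(\R)\leq C\eta^{11}n\leq C\eta\sigma^2$, which gives (K5). In (K4), the first term is at most $C|\Rc_y|^2/(n\sigma)\leq C\eta\sigma$, while $n^{-2}\ps{H}{Y}\geq c\sigma$. So (K4) holds.

For the interior point take $\R=\Id$, $G=(1-\frac2n)\,\id\otimes\id$, $E=0$ and $Z=\frac12\ric$. The map $\id\otimes\id$ is interior to $\cG$, because
\[\tfrac12\sum_\pm(\id\pm sA)\otimes(\id\pm sB)=\id\otimes\id+s^2A\otimes B\]
for all $A,B\in\cS$. We have $G(\id)=(n-2)\id<\ric$ and $\R-\Gamma(G)=\frac2n\Id$. Also $D=\frac2n\id\otimes\id-1$, so $\|D_y\|\leq2$. All the conditions therefore hold strictly.
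\end{proof}

Thus $\cC$ is a curvature cone, and part (i) of Theorem \ref{thm:main} holds.

\section{Invariance of the cone}\label{sec:inv}

We extend Hamilton's ODE to the space of states as follows:
\begin{equation}\label{eq:ode}
\begin{aligned}
\R'&=Q(\R),&G'&=\Phi G+\eta^2k\,\id\otimes\ric,\\
Z'&=\Rc(Z)-\eta^3nkZ,\qquad&E'&=\Phi(E+D).
\end{aligned}
\end{equation}
Since $(\id\otimes\id)\Rc=\id\otimes\ric$, we have $G'+E'=\Rc^2$. Lemma \ref{lem:Q} then gives
\begin{equation}\label{eq:errors}
D'=\Theta,\qquad(\R-\Gamma(G))'=\Gamma(\Phi E)+\Gamma(\Phi D)+Q_1(\R).
\end{equation}

\begin{prop}\label{prop:inv}
The system \eqref{eq:ode} preserves $\cK$. Consequently $\cC$ is Ricci flow invariant.
\end{prop}
\begin{proof}
By Lemmas \ref{lem:initial} and \ref{lem:nagumo}, it is enough to show that, at each point of $\cK$, the vector field lies in the tangent cone to each of the sets (K1)--(K6). By homogeneity we may assume $k=1$. We write $N=N(\R)$ and normalize the test matrices $H\in\cP$ by $\tr H=n$. Conditions (K1), (K2) and (K4) are then compact families of inequalities. For these, it suffices to show that each inequality which is an equality at the given state has a derivative of the correct strict sign.

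We first note that
\begin{equation}\label{eq:growth}
k'\geq n,\qquad\sigma'\geq cn\sigma,\qquad Y'=\Phi(Y)+Y_1\quad\text{with}\quad Y_1\geq\tfrac12\eta^2n^2\sigma\,\id .
\end{equation}
The first inequality is $|\ric|^2\geq\scal^2/n$. For the others, $Y'=\Rc(Y)-\eta^3n(\eta^5\sqrt nZ)$ and $\eta^5\sqrt nZ\leq Y\leq Cn\sigma\,\id$. Moreover $\tr\Rc(Y)\geq cn\tr Y$ and $\Rc(Y)=\Phi(Y)+\eta^2n^2\sigma\,\id$.

\begin{claim}
The vector field is tangent to (K3).
\end{claim}
We use Lemma \ref{lem:basic}(i). The vector $Z'$ is an element of $\cP$ minus a multiple of $Z$. Next,
\[(\ric-Z)'=\Rc(\ric-Z)+\eta^3nZ\geq0,\qquad G'=\sum\Phi(A_i)\otimes B_i+\eta^2\,\id\otimes\ric\in\cG .\]
Finally $(\ric-G(\id))'=\Phi(\ric-G(\id))$, and $1+s\Phi$ is positive for small $s$. The claim follows.

\begin{claim}\label{claim:norms}
For suitable $C_1$ and $C_2$, the vector field is tangent to (K5) and (K6).
\end{claim}
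Since $\Phi$ is self-adjoint, the matrix of $(\Phi L)_{xy}$ is $\Phi_x^*L_y$. By \eqref{eq:Gamma} and Lemma \ref{lem:basic},
\[N(\Gamma(\Phi E))\leq2\max\|\Phi_x\|\,|E_y|\leq Cn\sigma,\]
with $C$ independent of $C_1,C_2$. By \eqref{eq:growth} we can fix $C_1$ so that $C_1\sigma'\geq(C+1)n\sigma$.

Now $N\leq C(1+\sigma)$, so Lemma \ref{lem:bounds} gives $\|D_y'\|=\|\Theta_y\|\leq Cn(1+\sigma)$, with $C$ independent of $C_2$. By \eqref{eq:growth} we can fix $C_2$ so that $\|D'_y\|\leq C_2(k+\sigma)'$. This settles (K6).

The remaining terms in \eqref{eq:errors} satisfy
\[N(\Gamma(\Phi D))+N(Q_1(\R))\leq2\max|\Phi_x|\,\|D_y\|+\sqrt nN^2\leq C\sqrt n(1+\sigma)^2\leq C\eta^4n\sigma .\]
This is less than $n\sigma$. Hence $N((\R-\Gamma(G))')\leq C_1\sigma'$, which settles (K5).

\begin{claim}
The vector field is tangent to (K4).
\end{claim}
Denote the left hand side of (K4) by $\Psi_H(X,Y)$, and suppose that it vanishes for some $H$ and $y$. We have $X_l'=\Phi(X_l)+\Phi(D_ye_l)$ and $Y'=\Phi(Y)+Y_1$. Accordingly, the derivative of $\Psi_H$ is a sum of three terms.

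For small $s\geq0$, put $\Lambda=1+s\Phi$. This map is positive and self-adjoint, and $\Lambda H\in\cP$. By Lemma \ref{lem:choi},
\[\Psi_H(\Lambda X,\Lambda Y)\leq\Psi_{\Lambda H}(X,Y)\leq0 .\]
So the direction $(\Phi X,\Phi Y)$ contributes a nonpositive term.

Since $X_lY^{-1}X_l$ decreases when $Y$ increases, $Y_1$ contributes at most $-n^{-2}\ps{H}{Y_1}\leq-\frac12\eta^2n\sigma$.

The last term is at most
\[2\|H\|\,\|Y^{-1}\|\,|E_y|\,|\Phi|\,\|D_y\|\leq C\sqrt n(1+\sigma)^2\leq C\eta^4n\sigma .\]
The sum is negative, which proves the claim.

\begin{claim}
The vector field is tangent to (K1).
\end{claim}
Let $x,u$ be orthonormal and put $K=\R(x,u,x,u)$. Recall that $\ric(x,x)'=\ps{J_x}{\ric}$. By Lemma \ref{lem:basic}, $1\leq N^2\leq C\eta^{10}n$.

Suppose first that $K=a_1\ric(x,x)$. By (K1), the matrix $H=J_x+K\,x\odot x$ has eigenvalues between $b_1\ric(x,x)$ and $a_1\ric(x,x)$. Its trace is $(1+a_1)\ric(x,x)$. Hence $H\in\cP$, and (K2) gives
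\[\ps{J_x}{J_u}\leq\Rc(H)(u,u)\leq a\ps{\ric}{H}=a\ps{J_x}{\ric}+O(1).\]
By \eqref{eq:Qsec},
\[(K-a_1\ric(x,x))'\leq-\eta a\ps{J_x}{\ric}+CN^2\leq-c\eta n+C\eta^{10}n<0 .\]

Suppose now that $K=b_1\ric(x,x)$. We use a second variation argument of the kind introduced for isotropic curvature (see \cite{BS,Wi}). The function
\[(x,u)\mapsto\R(x,u,x,u)-b_1\ric(x,x)\bigl(|u|^2-\ps{x}{u}^2/|x|^2\bigr)\]
is nonnegative and vanishes at our pair. Let $W=\{x,u\}^\perp$ and expand the function at $(x+sv,u+sw)$, with $v,w\in W$. By \eqref{eq:split}, the coefficient of $s^2$ is
\[D_1(v,v)+D_2(w,w)+2B(v,w),\]
where $D_1,D_2,B$ are the restrictions to $W$ of
\[J_u-b_1\ric,\qquad J_x-K\,\id,\qquad\tfrac32\Omega(x,u)-S(x,u).\]
This quadratic form is nonnegative. The rows of $S(x,u)$ in the directions $x$ and $u$ have norm at most $N$. So Lemma \ref{lem:block} gives
\[\ps{D_1}{D_2}\geq\tr B^2\geq|S(x,u)|^2-CN^2 .\]
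On the other hand $J_x$, $J_u$ and $b_1\ric$ have operator norm $O(1)$, so
\[\ps{D_1}{D_2}=\ps{J_x}{J_u}-b_1\ps{J_x}{\ric}-K\tr D_1+O(1).\]
By \eqref{eq:ric}, $\tr D_1=\ric(u,u)-b_1\scal+O(1)\geq c\eta n$. Inserting these facts in \eqref{eq:Qsec}, we get
\[(K-b_1\ric(x,x))'\geq K\tr D_1-CN^2\geq c\eta n-C\eta^{10}n>0 .\]
The claim is proved.

It remains to treat (K2). Suppose that $F_t(H,u)=0$. Then
\begin{equation}\label{eq:active}
\Rc(H)(u,u)=t\ps{\ric}{H}+O(\eta n).
\end{equation}
We first show that this almost determines $\Omega_u$. Put $T=t\ric$, so that $\|T\|=O(1)$.

\begin{claim}\label{claim:shape}
For every unit vector $v$, $\ |\Omega(u,v)-u\wedge Tv|\leq C(\sqrt\sigma+\sigma)$.
\end{claim}
Write $G$ as in Lemma \ref{lem:basic}(v), and replace each term $A\otimes B$ by $\frac12(A\otimes B+B\otimes A)$. This changes neither $\Gamma(G)$ nor $\sum\tr A_i\tr B_i$. We have $\sum\|A_i\|\|B_i\|=O(1)$, and $\R=\sum A_i\wedge B_i$ up to an error of norm $N(\cdot)\leq C_1\sigma$. Since $n\sigma\geq1$, it follows that
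\begin{align*}
\Omega(u,v)&=\sum A_iu\wedge B_iv+O(\sigma),\\
\ric&=\sum(\tr A_i)B_i+O(n\sigma)\qquad\text{in operator norm},\\
\Rc(H)(u,u)&=\sum A_i(u,u)\ps{B_i}{H}+O(n\sigma).
\end{align*}
Let $t_2=a_2$ if $t=a$, and $t_2=b_2$ if $t=b$. The matrices
\[\hat A_i=\pm\bigl(t_2(\tr A_i)\,\id-A_i\bigr)\]
are nonnegative, with $\|\hat A_i\|\leq C\tr A_i/n$. By \eqref{eq:active} and $\eta\leq\sigma$,
\[\sum\hat A_i(u,u)\ps{B_i}{H}=\pm\bigl(t_2\ps{\ric}{H}-\Rc(H)(u,u)\bigr)+O(n\sigma)=O(n\sigma).\]
We have $\ps{B_i}{H}\geq c\tr B_i$ and $|\hat A_iu|^2\leq\|\hat A_i\|\hat A_i(u,u)$. So the Cauchy--Schwarz inequality gives
\[\sum|\hat A_iu|\,\|B_i\|\leq C\Bigl(\sum\frac{\tr A_i\tr B_i}{n^2}\Bigr)^{1/2}\Bigl(\sum\frac{\hat A_i(u,u)\tr B_i}{n}\Bigr)^{1/2}\leq C\sqrt\sigma .\]
We may thus replace $A_iu$ by $t_2(\tr A_i)u$ in the formula for $\Omega(u,v)$, at a cost of $O(\sqrt\sigma)$. Since $t_2\sum(\tr A_i)B_i=T+O(\sigma)$, the claim follows.

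\begin{claim}
$F_t(H,u)'<0$.
\end{claim}
Differentiating with the help of Lemma \ref{lem:Q}, we obtain
\begin{equation}\label{eq:Fprime}
\begin{split}
F_t(H,u)'={}&F_t(\Rc(H),u)-\eta^4\ps{Z}{H}\\
&\pm\Bigl(\Theta(H)(u,u)+|T|^2H(u,u)-t^2\scal\,\Rc(H)(u,u)\Bigr).
\end{split}
\end{equation}
The first term is nonpositive because $\Rc(H)\in\cP$. The second is at most $-c\eta^4n^2\zeta$.

We have $2S(u,p)(v,w)=\Omega(u,v)(p,w)+\Omega(u,w)(p,v)$. So, by \eqref{eq:Theta}, $\Theta(H)(u,u)$ is a quadratic form in $\Omega_u$, bounded by $C|\Omega_u|^2$. Let us evaluate it on the model $\Omega(u,v)=u\wedge Tv$, for which $S(u,p)=\ps{u}{p}T-u\odot Tp$. The two sums in \eqref{eq:Theta} are
\[\tfrac34\cdot2\ps{H}{T^2}+O(1)\qquad\text{and}\qquad|T|^2H(u,u)+\tfrac12\ps{H}{T^2}+O(1).\]
The model has norm $O(\sqrt n)$. By Claim \ref{claim:shape}, it differs from $\Omega_u$ by $O(\sqrt n(\sqrt\sigma+\sigma))$. Therefore
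\[\Theta(H)(u,u)=\ps{H}{T^2}-|T|^2H(u,u)+O\bigl(n(\sqrt\sigma+\sigma^2)\bigr).\]
Using \eqref{eq:active} and $t^2\scal=O(1)$, we see that the second line of \eqref{eq:Fprime} equals
\begin{equation}\label{eq:slow}
\pm t^2\ps{H}{\ric\,(\ric-t\scal\cdot\id)}+O\bigl(n(\sqrt\sigma+\sigma^2)\bigr).
\end{equation}

By \eqref{eq:ric}, the matrix $\mp(\ric-t\scal\cdot\id)$ is nonnegative up to a term of operator norm $O(1)$. It commutes with $\ric$, and its trace $|tn-1|\,n^2$ is at least $\frac34n^2$. Since $H\geq c\,\id$ and $\ric\geq cn\,\id$, the main term of \eqref{eq:slow} is at most $-cn$.

To bound the error, recall that $\sigma=\eta+\eta^5\sqrt n\,\zeta$ with $\zeta\leq1$. Hence
\[\sqrt\sigma\leq2\sqrt\eta+\eta^{9/2}\sqrt n\,\zeta,\qquad\sigma^2\leq2\eta^2+2\eta^{10}n\zeta .\]
By \eqref{eq:n}, the error is $O(\sqrt\eta\,n+\eta^5n^2\zeta)$. Altogether,
\[F_t(H,u)'\leq-(c-C\sqrt\eta)\,n-(c-C\eta)\,\eta^4n^2\zeta<0 .\]
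This proves the claim, and the invariance of $\cK$.

The first equation of \eqref{eq:ode} does not involve the other variables, and these solve linear equations once $\R$ is given. So every solution of Hamilton's ODE starting in $\cC$ lifts to a solution in $\cK$, and hence stays in $\cC$.
\end{proof}

\section{Ricci flows with curvature in the cone}\label{sec:conv}

We now prove part (iii) of Theorem \ref{thm:main}. The damping term in the equation for $Z$ makes $\R$ close to $\Gamma(G)$ wherever the curvature is large.

\begin{prop}\label{prop:pinch}
Every bounded subset of $\cC$ is contained in a closed convex $O(n)$-invariant set $\mathcal F\subset\cC$ which is preserved by Hamilton's ODE and has the following property. If $\R\in\mathcal F$ and $\scal$ is large enough, then
\begin{equation}\label{eq:pic2}
\R_{1313}+\lambda^2\R_{1414}+\mu^2\R_{2323}+\lambda^2\mu^2\R_{2424}-2\lambda\mu\R_{1234}\geq\frac{c}{n^2}\scal
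\end{equation}
for all orthonormal four-frames and all $\lambda,\mu\in[-1,1]$.
\end{prop}
\begin{proof}
We intersect with translated cones, as in the pinching constructions of \cite{Ha,BW}. Choose $k_0$ such that $k\leq k_0$ on the given set. Put $\tau_j=(1-\eta^4)^j$, $m_0=0$ and $\cK_0=\cK$. Define inductively
\[\cK_j=\cK_{j-1}\cap\{Z\leq\tau_j\ric+m_j\,\id\},\]
where $m_j>2m_{j-1}$ is so large that $\cK_j\supset\cK\cap\{k\leq k_0\}$.

We claim that \eqref{eq:ode} preserves $\cK_j$. Small multiples of an interior point of $\cK$ are interior to $\cK_j$. So by Lemma \ref{lem:nagumo} and induction, it suffices to consider a state in $\cK_j$ and a unit vector $v$ with $Z(v,v)=\tau_j\ric(v,v)+m_j$. The inequality of index $j-1$ gives
\[\tfrac12m_j\leq\eta^4\tau_{j-1}\ric(v,v)\leq C\eta^4\tau_jnk .\]
Since $\Rc$ is positive,
\begin{align*}
(Z-\tau_j\ric)'(v,v)&=\Rc(Z-\tau_j\ric)(v,v)-\eta^3nkZ(v,v)\\
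&\leq(m_j-\eta^3\tau_jnk)\ric(v,v)<0 .
\end{align*}
This proves the claim.

Choose $j$ with $\eta^5\sqrt n\,\tau_j\leq\eta/2$, and let $\mathcal F$ be the projection of $\cK_j$. It is closed because the projection is proper. On $\cK_j$ we have $\zeta\leq\tau_jk+m_j/n$. So for large $k$ we get $\sigma\leq2\eta k$, and
\[N(\R-\Gamma(G))\leq2C_1\eta k .\]
In particular $\sum\tr A_i\tr B_i\geq\scal(\Gamma(G))\geq\frac12n^2k$. As $A_i,B_i\in\cP$, it follows that
\[\Gamma(G)\geq b_2^2\sum\tr A_i\tr B_i\ \Id\geq ck\,\Id\]
as operators on $\Lambda^2\mathbb{R}^n$. The left hand side of \eqref{eq:pic2} is therefore at least $(c-C\eta)k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(iii)]
Let $g(t)$ be the maximal Ricci flow starting from the given metric. The scalar curvature is positive, so the flow becomes singular in finite time. By Hamilton's maximum principle, its curvature stays in a set $\mathcal F$ as in Proposition \ref{prop:pinch}. In particular the scalar curvature controls the full curvature, and is unbounded.

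Rescale the flow at points $(p_i,t_i)$ where $\scal$ attains its maximum over $M\times[0,t_i]$ and tends to infinity. By Perelman's noncollapsing theorem \cite{Pe} and Hamilton's compactness theorem \cite{Ha2}, a subsequence converges to a complete nonflat ancient solution. The limit has curvature in $\cC$ and satisfies \eqref{eq:pic2} everywhere.

Such a metric has nonnegative complex sectional curvature and is PIC1 pinched. A complete manifold with these two properties is flat or compact \cite{LT}, so the limit is compact. A compact ancient solution with $\scal\geq0$ which satisfies \eqref{eq:pic2} for $\mu=1$ has constant curvature \cite[Theorem 2]{BHS}. Hence $g(t_i)$ is strictly $1/4$-pinched for large $i$, and the normalized flow converges by \cite{BS}.
\end{proof}

For the last sentence of Theorem \ref{thm:main}, note that the hypothesis of (i) itself forces $n\geq2/\eps(\delta)$, since $\rot(\R)\geq2K_{\min}/n$.

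\section{Harmonic two-spheres and manifolds of small mean rotation}\label{sec:top}

In this section we prove Theorem \ref{thm:top} and Corollary \ref{cor:op}. We follow the strategy of Micallef and Moore \cite{MM}, which is to bound the index of harmonic two-spheres from below. Their global holomorphic sections need not decrease the energy in our situation. We use sections which are almost parallel on a well chosen domain instead.

\begin{prop}\label{prop:index}
Let $\mathcal E$ be a Hermitian bundle of rank $n$ over $\mathbb{C}$, with a unitary connection $\nabla$ of curvature $F$. Let $V\geq0$ be a smooth function, not identically zero, such that $\|F(\partial_x,\partial_y)\|_1\leq nV/1600$. Then the form
\[q(s)=\int_{\mathbb{C}}|\nabla s|^2-V|s|^2\]
is negative definite on a space of compactly supported sections of dimension at least $n/2$.
\end{prop}
\begin{proof}
Put $\theta=1/1600$ and $\beta=iF(\partial_x,\partial_y)$.

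\emph{Step 1: the domain.} Consider discs centred at a point where $V>0$. The first Dirichlet eigenvalue $\lambda$ of $-\Delta\varphi=\lambda V\varphi$ depends continuously on the radius. It tends to infinity for small discs. It tends to zero for large discs, by the logarithmic cutoff. Choose the disc so that $\lambda=1/48$, and let $\varphi>0$ be the eigenfunction.

We truncate $\varphi$ in the manner of Maz'ya's capacitary estimates. Put $m(t)=\int_{\{\varphi\geq t\}}V$. Let $\tau>0$ maximize the upper semicontinuous function $t^2m(t)$, and put $m=m(\tau)>0$. Choose a regular value $t_0\in[\tau/2,2\tau/3]$ of $\varphi$, and set
\[U=\{\varphi>t_0\},\qquad\psi=\min\Bigl(1,\frac{\varphi-t_0}{\tau-t_0}\Bigr)\quad\text{on }U .\]
Since $\varphi$ is superharmonic, $\overline U$ is a finite disjoint union of smooth closed topological discs. The function $\psi$ is superharmonic on $U$ and vanishes on $\partial U$. From $m(t)\leq\tau^2m/t^2$ we get
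\[\int_UV\leq4m,\qquad\int_UV\varphi\leq\frac\tau2\,m\Bigl(\frac\tau2\Bigr)+\int_{\tau/2}^\infty m(t)\,dt\leq4\tau m .\]
Therefore
\begin{equation}\label{eq:psi}
\int_U|\nabla\psi|^2=\frac{\lambda}{\tau-t_0}\int_UV\varphi\psi\leq12\lambda m=\frac m4 .
\end{equation}

\emph{Step 2: an almost parallel frame.} Give $\mathcal E$ the holomorphic structure $\nabla^{0,1}$. By Donaldson's solution of the Dirichlet problem \cite{Do}, a Hermitian metric on the boundary of a compact Riemann surface extends to a flat metric on any holomorphic bundle. Apply this to the given metric on $\partial U$. As the components of $\overline U$ are discs, we obtain a holomorphic frame $g:\mathbb{C}^n\to\mathcal E$ over $\overline U$ which is orthonormal along $\partial U$.

Let $h=g^*g$, and let $\pi$ be the orthogonal projection of $\mathbb{C}^n\oplus\mathcal E$ onto the graph of $g$. The graph is a holomorphic subbundle with Gram matrix $1+h$. The Chern--Weil formula for this subbundle, and for $\mathcal E$ itself, reads
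\[\Delta\log\det(1+h)=|\nabla\pi|^2-2\tr(\pi_{\mathcal E}\beta),\qquad\Delta\log\det h=-2\tr\beta .\]
Here $\pi_{\mathcal E}$ is the diagonal block of $\pi$ on $\mathcal E$, so $\|2\pi_{\mathcal E}-1\|\leq1$. If $e^{2r_j}$ are the eigenvalues of $h$, put
\[u=\log\det(1+h)-\tfrac12\log\det h-n\log2=\sum_j\log\cosh r_j .\]
Then $u\geq0$, $u=0$ on $\partial U$, and
\begin{equation}\label{eq:u}
\Delta u\geq|\nabla\pi|^2-\theta nV .
\end{equation}
Since $\psi$ is superharmonic, $\int_U\psi\,\Delta u=-\int_U\ps{\nabla\psi}{\nabla u}\leq0$. Multiplying \eqref{eq:u} by $\psi$ thus gives
\begin{equation}\label{eq:pi}
\int_U\psi|\nabla\pi|^2\leq4\theta nm .
\end{equation}
Multiplying \eqref{eq:u} by $u$ and using the definition of $\lambda$ gives
\[\frac{\lambda}{4m}\Bigl(\int_UVu\Bigr)^2\leq\lambda\int_UVu^2\leq\int_U|\nabla u|^2\leq\theta n\int_UVu .\]
Hence
\begin{equation}\label{eq:Vu}
\int_UVu\leq192\,\theta nm .
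\end{equation}

Let $\xi=2g(1+h)^{-1}$. This is twice an off-diagonal block of $\pi$, so $|\nabla\xi|^2\leq2|\nabla\pi|^2$. The eigenvalues of $\xi^*\xi$ are $(\cosh r_j)^{-2}$. So $\xi^*\xi\leq1$ and $\tr(1-\xi^*\xi)\leq2u$.

\emph{Step 3: the test sections.} For $v\in\mathbb{C}^n$, extend $s_v=\psi\,\xi v$ by zero outside $U$. We have $\psi=1$ on $\{\varphi\geq\tau\}$. Together with \eqref{eq:psi}, this gives
\[q(s_v)\leq-\frac m2|v|^2+P(v),\qquad P(v)=\int_U2\psi^2|(\nabla\xi)v|^2+V\ps{(1-\xi^*\xi)v}{v}.\]
The Hermitian form $P$ is nonnegative. By \eqref{eq:pi} and \eqref{eq:Vu}, its trace is at most $(16+384)\theta nm=nm/4$. So at most $n/2$ of its eigenvalues are $\geq m/2$. On the span of the other eigenvectors, $v\mapsto q(s_v)$ is negative definite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:top}]
The hypothesis forces $n\geq4000$. Choose a smooth function $\kappa$ on $M$ with $\frac45K_{\min}\leq\kappa\leq K_{\min}$. Let $f:\mathbb{S}^2\to M$ be a nonconstant harmonic map. It is weakly conformal. In a stereographic coordinate, put $V=(\kappa\circ f)\,|f_x|^2$.

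If $s^\top$ is the component of $s$ in the image of $df$, then
\[\R(s,f_x,s,f_x)+\R(s,f_y,s,f_y)\geq K_{\min}|f_x|^2\bigl(2|s|^2-|s^\top|^2\bigr)\geq V|s|^2 .\]
So the second variation of the energy is at most $q$. The curvature of $f^*TM$ satisfies
\[\|F(\partial_x,\partial_y)\|_1\leq n\rot(\R)\,|f_x|^2\leq nV/1600 .\]
Complexification does not change the index. So Proposition \ref{prop:index}, applied to $f^*TM\otimes\mathbb{C}$, shows that $f$ has index at least $n/2$.

Micallef and Moore \cite{MM} proved that a closed manifold with $\pi_j\neq0$, $j\geq2$, contains a nonconstant harmonic two-sphere of index at most $j-2$. Hence $\pi_j(M)=0$ for $j\leq n/2$. By the Hurewicz theorem and Poincar\'e duality, $M$ is a homotopy sphere. By Smale's theorem it is homeomorphic to $\mathbb{S}^n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:op}]
We have $K_{\max}\leq\|\R\|$ and
\[\rot(\R)\leq N(\R)/\sqrt n\leq\sqrt{2/n}\,\|\R\|.\]
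So (ii) follows from Theorem \ref{thm:top}, applied to the universal cover.

For (i), take $\gamma=1/(2\alpha+2)$ and $\delta=2n^{-\gamma}$. The hypothesis implies that $\delta\leq1$ and that $M$ is $\delta$-pinched. It also gives
\[\rot(\R)\leq n^{\gamma-1/2}K_{\min}=(\delta/2)^\alpha K_{\min}.\]
So Theorem \ref{thm:main} applies.
\end{proof}

\appendix
\section{Three facts about convex sets and positive matrices}

The results of this appendix are standard. We include their short proofs.

\begin{lem}\label{lem:nagumo}
Let $\cK$ be the intersection of finitely many closed convex sets $\cK^{(i)}$ which have a common interior point. Suppose that a smooth vector field lies in the tangent cone to each $\cK^{(i)}$ at every point of $\cK$. Then its forward flow preserves $\cK$.
\end{lem}
\begin{proof}
Let $x_0$ be the common interior point, and let $v$ be the vector at $x\in\cK$. For $s>0$, the vector $v+s(x_0-x)$ is interior to each tangent cone. So it points into every $\cK^{(i)}$, and hence into $\cK$. Letting $s\to0$ shows that $v$ is in the tangent cone to $\cK$. The conclusion is then Nagumo's invariance criterion (see \cite{Ha}).
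\end{proof}

The next lemma is the Kadison--Choi inequality \cite{Ch}.

\begin{lem}\label{lem:choi}
Let $\Lambda\in\mathrm{End}(\cS)$ be positive, and let $X,Y\in\cS$ with $Y>0$ and $\Lambda(Y)>0$. Then
\[\Lambda(X)\Lambda(Y)^{-1}\Lambda(X)\leq\Lambda(XY^{-1}X).\]
\end{lem}
\begin{proof}
Diagonalize simultaneously, so that $Y=\sum v_iv_i^T$ and $X=\sum\lambda_iv_iv_i^T$. Then $XY^{-1}X=\sum\lambda_i^2v_iv_i^T$, and
\[\begin{pmatrix}\Lambda(Y)&\Lambda(X)\\ \Lambda(X)&\Lambda(XY^{-1}X)\end{pmatrix}=\sum_i\begin{pmatrix}1&\lambda_i\\ \lambda_i&\lambda_i^2\end{pmatrix}\otimes\Lambda(v_iv_i^T)\geq0 .\]
Now take the Schur complement.
\end{proof}

\begin{lem}\label{lem:block}
If the real symmetric matrix $\left(\begin{smallmatrix}D_1&B\\B^T&D_2\end{smallmatrix}\right)$, with square blocks, is nonnegative, then $\ps{D_1}{D_2}\geq\tr B^2$.
\end{lem}
\begin{proof}
The matrix $\left(\begin{smallmatrix}D_2&-B^T\\-B&D_1\end{smallmatrix}\right)$ is orthogonally conjugate to the given one. So the trace of their product, which is $2\ps{D_1}{D_2}-2\tr B^2$, is nonnegative.
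\end{proof}

\end{document}
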